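\documentclass[aps,prd,12pt,amsmath,amssymb]{revtex4-2}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\mz}{m_{\rm Z}}
\newcommand{\mh}{m_{\rm H}}
\newcommand{\mw}{m_{\rm W}}
\newcommand{\cA}{{\cal A}}
\newcommand{\cF}{{\cal F}}
\newcommand{\bb}{\bar b}
\newcommand{\av}[1]{\left\langle #1\right\rangle}

\begin{document}

\title{Stable electroweak monopoles of arbitrary charge}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the bosonic Weinberg-Salam theory has a stable magnetic monopole for every
Dirac charge $P=n/(2e)$, with $n$ even or odd. It is smooth away from the pointlike
hypercharge pole at its center, it is non-Abelian for $|n|\geq 2$, and it is an absolute
minimum of the regularized energy, with no symmetry imposed. We bound its energy from both
sides in closed form. For the physical couplings and large $\nu=|n|/2$, the energy lies between
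$8.23\,\nu^{3/2}$ and $8.25\,\nu^{3/2}$, about $28\%$ below the value reported for the axially
symmetric multi-monopoles. The two coefficients coincide when the Higgs and Z masses are
equal. We also prove that, for large charge, all axially symmetric solutions with energy of
order $\nu^{3/2}$ have negative modes. Stable monopoles of lowest energy and large charge
therefore have no continuous rotational symmetry.
\end{abstract}

\maketitle
\tableofcontents

\section{INTRODUCTION}

A magnetic pole in electrodynamics must carry a charge $P=n/(2e)$ with integer $n$
\cite{Dirac}. Each of these Dirac monopoles is also a solution of the electroweak theory.
For $|n|\geq2$, however, it is unstable against W-boson condensation near its center
\cite{GV1}, and one would like to know what replaces it.

For $|n|=2$ there is the spherically symmetric non-Abelian monopole of Cho and Maison
\cite{CM}. Its existence was proved by Yang \cite{Yang}, and its linear stability was found by
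Gervalle and Volkov \cite{GV1}, who conjectured that stable non-Abelian monopoles exist for all
higher charges too. Every such solution keeps a pointlike hypercharge pole. The Coulomb energy
of the pole is infinite but depends only on $n$, and subtracting it leaves a regularized
energy $E$.

In Ref.~\cite{GV2}, which is our starting point, Gervalle and Volkov obtained axially symmetric
multi-monopoles numerically, up to $\nu\equiv|n|/2=100$, and found $E\approx 11.4\,\nu^{3/2}$ at
large charge. These solutions are free of line singularities only for even $n$. Their stability
was expected but not established. The same paper anticipated solutions without continuous
symmetries and proposed minimizing $E$ in three dimensions.

Related work concerns magnetic black holes. Building on the vortex lattice of Ambj{\o}rn and
Olesen \cite{AO}, Maldacena \cite{Mald} argued that a large magnetic charge is surrounded by a
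region of restored symmetry and then by a non-spherical ``corona'' of vortices, with energy of
order $|n|^{3/2}$. Black hole hair with only discrete symmetries has been found in
perturbation theory near the condensation threshold \cite{RW,GV3}. On this basis, and from the
repulsion of vortices, Ref.~\cite{GV3} argued that axially symmetric hair should decay into a
corona. The non-perturbative solutions of \cite{GV3} are again numerical and axially symmetric.
We know of no existence proof for non-Abelian electroweak monopoles with $|n|>2$, and of no
determination of their lowest energy.

Here we treat these questions analytically. We assume only that $\mh\geq\mz$, as in Nature,
and use the units of \cite{GV2}. The results are the following.

\medskip\noindent{\bf (A)} {\it For every $n\neq0$ the regularized energy attains its infimum
$E_n$. Every minimizer is a smooth solution on $\mathbb R^3\setminus\{0\}$, has no negative
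modes, and tends at infinity to the Dirac monopole of charge $n/(2e)$. It is non-Abelian if
$|n|\geq2$.}

\medskip\noindent{\bf (B)} {\it With $\sigma=0$ for even $n$ and $\sigma=1$ for odd $n$,
\begin{equation}\label{main}
C_-\,\nu^{3/2}-\sigma c_0\;\leq\;E_n\;\leq\;C_+\,\nu^{3/2}+{\cal O}(\nu^{4/3}),
\end{equation}
where $c_0$ is the constant \eqref{c0} and}
\begin{equation}\label{Cpm}
C_-=\frac{8\pi}{3}\,\frac{\mh}{\mw(\mh+\mw)},\qquad
\frac{C_+}{C_-}=1+\left(\frac{\mh^2}{\mz^2}-1\right)
\frac{(\mh-\mw)(\mh+4\mw)}{540\,\mw^2(\mh+\mw)^2}.
\end{equation}

\medskip\noindent{\bf (C)} {\it For every $K$ there is an $n_0$ such that each smooth axially
symmetric solution with $|n|\geq n_0$ and $E\leq K\nu^{3/2}$ has a negative mode. In particular,
for large $|n|$ only finitely many rotations leave a minimizer invariant up to gauge.}
\medskip

Statement (A) provides the stable monopoles conjectured in \cite{GV1}. For the physical
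couplings one has $8.232<C_-<C_+<8.250$ and $c_0<3$, so (B) fixes the large-charge energy to
about $0.2\%$. For $\mh=\mz$ it gives the leading term exactly. Statement (C) shows that the
stable monopoles of large charge are not to be found on an axially symmetric branch with the
energy growth seen in \cite{GV2}.

Section~\ref{S2} defines the theory and the energy. Sections~\ref{S3}, \ref{S4} and \ref{S5}
prove (A), (B) and (C), respectively, and Section~\ref{S6} lists what remains open. Two Appendices
treat regularity, the far field, and a gauge needed to join the center to the exterior.

\section{ELECTROWEAK THEORY}\label{S2}

We combine the hypercharge and SU(2) potentials into the U(2) connection
$\cA=\frac12(B+\tau^aW^a)$, with $D=d-i\cA$ and $\cF=d\cA-i\cA\wedge\cA$. The magnetic fields are
defined by $\frac12\epsilon_{ijk}\cF_{jk}=\frac12(b_i+\tau^aw^a_i)$. With $\Phi$ the Higgs doublet
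and $\rho=\Phi^\dagger\Phi$, static purely magnetic fields have the energy density
\begin{equation}\label{T}
T=\frac{|\vec b|^2}{2g'^2}+\frac{|\vec w|^2}{2g^2}+|D\Phi|^2+\frac\beta8(\rho-1)^2 ,
\end{equation}
where norms include the sum over isospin indices. Here $g=\cos\theta_{\rm W}$ and
$g'=\sin\theta_{\rm W}$ are positive, $e=gg'$, and
\begin{equation}
\mz^2=\frac12,\qquad \mw^2=\frac{g^2}{2},\qquad \mh^2=\frac\beta2 .
\end{equation}
We take $\beta\geq1$ throughout. The physical values are $g'^2=0.23$ and $\beta=1.88$.
The field equations are
\begin{equation}\label{eqs}
\begin{gathered}
\partial_jB_{ji}=-g'^2\,{\rm Im}(\Phi^\dagger D_i\Phi),\qquad
D_jW^a_{ji}=-g^2\,{\rm Im}(\Phi^\dagger\tau^aD_i\Phi),\\
D_jD_j\Phi=\frac\beta4(\rho-1)\Phi .
\end{gathered}
\end{equation}

\subsection{Fields with a hypercharge pole}

A pole of charge $n$ at the origin means that $\cA$ and $\Phi$ live on the rank-two Hermitian
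bundle ${\cal V}_n$ over $\mathbb R^3\setminus\{0\}$ with Chern number $n$. This bundle is unique
up to isomorphism. A reflection reverses $n$, so we take $n=2\nu>0$. Let $\av{\ }$ denote the
average over the sphere of radius $r$. The flux of $\vec b$ is $2\pi n$, hence
\begin{equation}\label{flux}
\av{b_r}=\frac{\nu}{r^2}\equiv\bb .
\end{equation}

Let $L^k$ be the line bundle of degree $k$ with the connection
$\frac k2(1-\cos\vartheta)\,d\varphi$. There are two useful ways of writing ${\cal V}_n$:
\begin{equation}\label{split}
L^n\oplus L^0\qquad\text{and}\qquad L^p\oplus L^q,\qquad
p=\frac{n+\sigma}2,\quad q=\frac{n-\sigma}2 .
\end{equation}
We call the corresponding direct sum connections $\cA_{\rm D}$ and $\cA_0$. Together with
$\Phi=(0,1)^{\rm T}$, the first is the Dirac monopole, for which $b_r=w^3_r=\bb$. The second has
$b_r=\bb$ and $w^3_r=\sigma/(2r^2)$. Its magnetic energy density is
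\begin{equation}
T_0=\frac{\bb^2}{2g'^2}+\frac{\sigma}{8g^2r^4}.
\end{equation}

\subsection{Regularized energy}

For odd $n$ the SU(2) field cannot be screened completely. Every connection obeys
\begin{equation}\label{Z2}
\av{|w_r|}\geq\frac{\sigma}{2r^2}.
\end{equation}
This follows from the usual holonomy description of $\mathbb Z_2$ charge \cite{Coleman}. Consider
parallel transport from the north pole down a fixed meridian, around the parallel at angle
$\vartheta$, and back. As $\vartheta$ runs from $0$ to $\pi$, this gives a loop in U(2) whose
determinant winds $n$ times. Its SU(2) factor therefore joins $1$ to $(-1)^n$. By the non-Abelian
Stokes formula, the length of this path on the unit sphere $S^3={\rm SU}(2)$ is at most
$\frac12\oint|w_r|\,dS$. For odd $n$ the length is at least $\pi$, which is \eqref{Z2}.

By \eqref{flux}, \eqref{Z2} and the Cauchy-Schwarz inequality, $\av T\geq T_0$. Hence
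\begin{equation}\label{E}
E[\cA,\Phi]=\int_0^\infty\left(\av T-T_0\right)4\pi r^2dr
\end{equation}
has a non-negative integrand. For even $n$ this is the regularized energy of \cite{GV2}. For odd
$n$ we also subtract the unavoidable SU(2) term, which does not depend on the fields and does not
affect \eqref{eqs}.

We admit all fields of Sobolev class $H^1_{\rm loc}$ on $\mathbb R^3\setminus\{0\}$ and denote by
$E_n$ the infimum of $E$. The energy in a spherical shell is continuous in the $H^1$ norm, so
$\av T\geq T_0$ extends to such fields for almost every $r$. No boundary conditions are imposed.
If $E<\infty$, then $r^4(\av T-T_0)\to0$ along some sequence $r\to0$, and so
\begin{equation}\label{origin}
\liminf_{r\to0}\;r^2\av{|w_r|}=\frac\sigma2 .
\end{equation}

A \emph{negative mode} of a solution is a smooth perturbation, compactly supported in
$\mathbb R^3\setminus\{0\}$, on which the second variation of $E$ is negative. We call a solution
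without negative modes \emph{stable}. As in \cite{GV1,GV2}, the pole itself is not allowed to
split.

\section{STABLE MONOPOLES}\label{S3}

The direct method often fails for multi-solitons because part of the charge escapes to infinity.
Here the charge is a property of the bundle on every sphere, and it survives weak limits.

First, $E_n$ is finite. Indeed, take $(\cA_0,\Phi=0)$ for $r<1$, the Dirac monopole for $r>2$, and
any smooth interpolation in between.

Let $(\cA_k,\Phi_k)$ be a minimizing sequence and let $S_j$ be the shell $1/j\leq r\leq j$. Since
the integrand of \eqref{E} is non-negative,
\begin{equation}\label{sup}
E=\sup_j\int_{S_j}(T-T_0)\,d^3x .
\end{equation}
Thus on each shell $\cF_k$ and $D\Phi_k$ are bounded in $L^2$, and $\Phi_k$ is bounded in $L^4$.

We use Uhlenbeck's weak compactness theorem \cite{Uhl} in the form of Theorem~A$'$ of \cite{Wehr}.
Suppose a three-manifold is exhausted by compact submanifolds that are deformation retracts of
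it, and a sequence of $H^1_{\rm loc}$ connections with compact gauge group has curvature bounded in
$L^2$ on each of them. Then, after $H^2_{\rm loc}$ gauge transformations, a subsequence converges
weakly in $H^1$ on each of them to a connection on the same bundle.

The shells satisfy this hypothesis. In the resulting gauge $\cA_k$ is locally bounded in $L^6$, so
$d\Phi_k=D\Phi_k+i\cA_k\Phi_k$ is locally bounded in $L^2$. A further subsequence of
$(\cA_k,\Phi_k)$ therefore converges to some $(\cA,\Phi)$, weakly in $H^1_{\rm loc}$ and strongly in
$L^4_{\rm loc}$. Products of two fields converge in $L^2_{\rm loc}$. Hence $\cF_k$, $D\Phi_k$ and
$\rho_k$ converge weakly in $L^2_{\rm loc}$ to $\cF$, $D\Phi$ and $\rho$. By lower semicontinuity of
the norms, each integral in \eqref{sup} is at most $E_n$ for the limit, so that $E[\cA,\Phi]=E_n$.

A minimizer solves \eqref{eqs} weakly and has no negative modes. Appendix~\ref{AA} shows that any
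solution with finite $E$ is smooth in a suitable gauge. It also shows that $D\Phi$, $\rho-1$ and
$\cF\Phi$ decay exponentially at infinity, while
\begin{equation}\label{far}
\vec b=\nu\,\frac{\vec r}{r^3}+{\cal O}(r^{-3}).
\end{equation}
In the unitary gauge one thus has $\vec w^{\,a}=\delta^{a3}\vec b$ up to exponentially small terms.
The electromagnetic field $(g/g')\vec b+(g'/g)\vec w^{\,3}$ reduces to $\vec b/e$, and the magnetic
charge is $P=n/(2e)$.

Suppose finally that the minimizer is Abelian, meaning that $\cA$ preserves a splitting of
${\cal V}_n$ into line bundles of degrees $k$ and $n-k$. Then $r^2\av{|w_r|}\geq|n-2k|/2$ for all
$r$, and \eqref{origin} gives $|n-2k|\leq1$. On a large sphere, on the other hand, one eigenvalue of
the radial curvature is close to $\nu/r^2$ and the other is exponentially small, so the degrees
are $n$ and $0$. Both conditions hold only for $n=1$, when the Dirac monopole has $E=0$ and is
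itself a minimizer. This completes the proof of (A).

\section{ENERGY OF THE MONOPOLES}\label{S4}

We first bound the energy on each sphere from below. We then construct planar fields that nearly
saturate this bound and assemble them into a three-dimensional configuration.

\subsection{Lower bound}

We use the Bogomol'nyi rearrangement of Ambj{\o}rn and Olesen \cite{AO}, but apply it only to an
adjustable fraction $t\in[0,1]$ of the Higgs gradient energy. Let $D_1,D_2$ be the covariant
derivatives along an oriented orthonormal frame on the sphere. Put $D_+=D_1+iD_2$ and
$S^a=\Phi^\dagger\tau^a\Phi$, so that $S^aS^a=\rho^2$. Integration by parts gives
\begin{equation}
\av{|D_1\Phi|^2+|D_2\Phi|^2}=\av{|D_+\Phi|^2}+\tfrac12\av{b_r\rho+w^a_rS^a}.
\end{equation}
Let $T_\parallel\leq T$ be the part of \eqref{T} that contains only $b_r$, $w_r^a$, $D_1\Phi$,
$D_2\Phi$ and the potential. Write $\bar\rho=\av\rho$, $\delta\rho=\rho-\bar\rho$ and
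$\delta b=b_r-\bb$. Completing the squares and using $g^2+g'^2=1$, we obtain the identity
\begin{align}\label{Bog}
\av{T_\parallel}-\frac{\bb^2}{2g'^2}
={}&Q_t(\bar\rho)+\frac{\beta-t^2}{8}\av{\delta\rho^2}
+(1-t)\av{|D_1\Phi|^2+|D_2\Phi|^2}+t\av{|D_+\Phi|^2}\nonumber\\
&+\frac1{2g^2}\av{\Big|w_r+\frac{tg^2}2S\Big|^2}
+\frac1{2g'^2}\av{\Big(\delta b+\frac{tg'^2}2\delta\rho\Big)^2},
\end{align}
where
\begin{equation}
Q_t(\bar\rho)=\frac{t\bb}2\,\bar\rho-\frac{t^2g^2}8\,\bar\rho^2+\frac\beta8(1-\bar\rho)^2 .
\end{equation}
All terms after $Q_t$ are non-negative because $\beta\geq1$.

Choose $t=\min(1,\bb/\mw^2)$. Then $Q_t$ is a quadratic with leading coefficient at least
$(\beta-g^2)/8$. On $\bar\rho\geq0$ it takes its minimum $\varepsilon_-$ at $\bar\rho=\rho_*$, where
\begin{equation}\label{table}
\begin{array}{lll}
\bb\leq\mw^2:&\rho_*=1,&\varepsilon_-=\dfrac{\bb^2}{2g^2};\\[3mm]
\mw^2\leq\bb\leq\mh^2:\quad&\rho_*=\dfrac{\mh^2-\bb}{\mh^2-\mw^2},\quad&
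\varepsilon_-=\dfrac\beta8-\dfrac{(\mh^2-\bb)^2}{4(\mh^2-\mw^2)};\\[3mm]
\bb\geq\mh^2:&\rho_*=0,&\varepsilon_-=\dfrac\beta8 .
\end{array}
\end{equation}
Therefore, on every sphere,
\begin{equation}\label{slice}
\av T-\frac{\bb^2}{2g'^2}\geq\varepsilon_-(\bb)+\frac{\beta-g^2}8(\bar\rho-\rho_*)^2 .
\end{equation}

The function $\varepsilon_-$ is continuously differentiable. Changing the variable from $r$ to
$\bb$ and integrating twice by parts gives
\begin{equation}\label{int}
\int_0^\infty\varepsilon_-\,4\pi r^2dr
=2\pi\nu^{3/2}\int_0^\infty\frac{\varepsilon_-\,d\bb}{\bb^{5/2}}
=\frac{8\pi}3\nu^{3/2}\int_0^\infty\frac{\varepsilon_-''\,d\bb}{\bb^{1/2}} .
\end{equation}
The last integral equals $1/\mw-1/(\mh+\mw)$, so the result is $C_-\nu^{3/2}$. This is the lower
bound in \eqref{main} for even $n$.

For odd $n$ we also use $\av T\geq T_0$ and $\varepsilon_-\leq\beta/8$, which give
$\av T-T_0\geq\varepsilon_--\min\{\beta/8,\,1/(8g^2r^4)\}$. The bound is thus lowered by at most
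\begin{equation}\label{c0}
c_0=\int_0^\infty\min\left\{\frac\beta8,\frac1{8g^2r^4}\right\}4\pi r^2dr
=\frac{2\pi}3\,\frac{\beta^{1/4}}{g^{3/2}} .
\end{equation}

\subsection{Vortex lattice}\label{lattice}

Fix a constant $\bb\in(\mw^2,\mh^2)$, set $\bar\rho=\rho_*(\bb)$, and define $s\in(0,1)$ by
\begin{equation}\label{s}
s\bb=\bb-\mw^2\bar\rho=\mh^2(1-\bar\rho).
\end{equation}
Consider the flat torus of the hexagonal lattice with cell area $2\pi/\bb$. In this subsection
$\av{\ }$ is the average over the torus, and $b,w^a$ are the field components normal to it.
The identity \eqref{Bog} holds here too. We construct fields for which its last four terms vanish
at $t=1$. The conditions for this do not involve $\beta$. They are the equations of \cite{AO}, whose
periodic solutions were shown to exist by Spruck and Yang \cite{SY}. We include a short variational
argument because we need bounds uniform in $\bb$.

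Let $\bar B$ be a potential of the constant field $\bb$. Let $\psi$ be the lowest Landau level
state on the torus, so that $D_+\psi=0$ for the potential $\bar B$, normalized by
$\av{|\psi|^2}=1$. For periodic functions $f,\chi$ of zero mean, define
\begin{equation}
J=\frac12\av{|\nabla f|^2}+\frac{2g^2}{g'^2}\av{|\nabla\chi|^2}
-2s\bb\,\ln\av{|\psi|^2e^f}+2g^2\bar\rho\,\ln\av{e^{-f/2-\chi}} .
\end{equation}
The last term is non-negative by Jensen's inequality. The Moser-Trudinger inequality on a closed
surface \cite{Fontana} states that $\ln\av{e^f}\leq{\rm const}+\frac1{16\pi}\int|\nabla f|^2$ for $f$
of zero mean. The third term is therefore at least $-\frac s4\av{|\nabla f|^2}-{\rm const}$, and $J$
is coercive in $H^1$. The exponential averages are weakly continuous in $H^1$, so $J$ has a
minimizer. In terms of
\begin{equation}
\rho=\bar\rho\,\frac{e^{-f/2-\chi}}{\av{e^{-f/2-\chi}}},\qquad
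y=\frac{\sqrt{s\bb}}2\,\frac{\psi\,e^{f/2}}{\av{|\psi|^2e^f}^{1/2}},
\end{equation}
the minimizer satisfies
\begin{equation}\label{EL}
-\Delta f=8|y|^2+g^2\rho-2\bb,\qquad-\Delta\chi=\frac{g'^2}2\,\delta\rho .
\end{equation}

Since $J(0,0)=0$, the $H^1$ norms of $f$ and $\chi$ are bounded uniformly in $\bb$. Their
exponentials are then uniformly bounded in every $L^k$ with $k<\infty$, and the two denominators are
bounded below by Jensen's inequality. Elliptic estimates for \eqref{EL} now bound all derivatives of
$f$ and $\chi$, uniformly for $\bb\in(\mw^2,\mh^2)$.

With $\zeta=x_1+ix_2$ and $*df=\partial_1f\,dx_2-\partial_2f\,dx_1$, define
\begin{equation}\label{planar}
\cA=\begin{pmatrix}B-\frac12Z&y\,d\zeta\\ y^*d\zeta^*&\frac12Z\end{pmatrix},\quad
\Phi=\begin{pmatrix}0\\ \sqrt\rho\end{pmatrix},\quad
B=\bar B+*d\chi,\quad Z=-*d\ln\rho .
\end{equation}
For any real function $h$, the operator $D_+$ with potential $-*dh$ annihilates $e^h$. Hence
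$D_+\Phi=0$. The off-diagonal curvature is $iD_+y$, taken with the potential
$B-Z=\bar B-*d(f/2)$, and it vanishes for the same reason. Next,
$\delta b=\Delta\chi=-g'^2\delta\rho/2$. Finally, \eqref{EL} and \eqref{s} give
\begin{equation}\label{lnrho}
-\Delta\ln\rho+4|y|^2=b-\frac{g^2}2\rho=s\bb-\frac12\delta\rho .
\end{equation}
The left side is twice the lower diagonal entry of the curvature, that is, $b-w^3$. Thus
$w^a=-g^2S^a/2$, and \eqref{Bog} reduces to
\begin{equation}\label{exc}
\av T-\frac{\bb^2}{2g'^2}=\varepsilon_-(\bb)+\frac{\beta-1}8\av{\delta\rho^2}.
\end{equation}

The variance of $\rho$ can be bounded without solving \eqref{EL}. Multiply \eqref{lnrho} by
$\rho^2$ and average. Dropping the non-negative terms $\av{\rho^2|y|^2}$ and
$\av{\rho^2\delta\rho}=\av{(\rho+\bar\rho)\delta\rho^2}$ leaves
$2\av{|\nabla\rho|^2}\leq s\bb\av{\rho^2}$. The first non-zero eigenvalue of $-\Delta$ on our torus
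is $4\pi\bb/\sqrt3$, so
\begin{equation}
\frac{8\pi}{\sqrt3}\av{\delta\rho^2}\leq s\left(\bar\rho^2+\av{\delta\rho^2}\right).
\end{equation}
Since $s<1$ and $8\pi/\sqrt3-1>27/2$, we get $\av{\delta\rho^2}\leq\frac2{27}s\bar\rho^2$. The right
side of \eqref{exc} is therefore at most
\begin{equation}\label{eplus}
\varepsilon_+(\bb)=\varepsilon_-(\bb)+\frac{(\beta-1)\,\mh^2}{108\,\bb}\,\rho_*^2(1-\rho_*).
\end{equation}
We use this formula for all $\bb$. Outside $(\mw^2,\mh^2)$ it gives $\varepsilon_+=\varepsilon_-$.

\subsection{Upper bound}

Let $\nu$ be large, and put $r_{\rm H}=\sqrt\nu/\mh$ and $r_{\rm W}=\sqrt\nu/\mw$. On
$L^n\oplus L^0$ we take trial fields of the form
\begin{equation}
\cA=\cA_{\rm D}+a,\qquad\Phi=(0,\phi)^{\rm T},\qquad
\cF=\cF_{\rm D}+\nabla\wedge a-i\,a\wedge a,
\end{equation}
where $\nabla$ is the covariant derivative of $\cA_{\rm D}$. For $r\geq r_{\rm H}-1$ the Dirac field
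$\cF_{\rm D}$ is bounded independently of $\nu$. Hence $T$ is bounded wherever $a$, $\phi$ and their
first derivatives are, and such fields can be cut off over a unit distance at bounded cost per unit
volume.

For $r<r_{\rm H}-1$ we take $\cA=\cA_0$ and $\phi=0$, so that $T-T_0=\beta/8=\varepsilon_+$.
Appendix~\ref{AB} identifies the two bundles \eqref{split} in such a way that
$\cA_0=\cA_{\rm D}+a_0$ with
\begin{equation}\label{a0}
|a_0|\leq{\rm const}\,\frac{\sqrt\nu}r,\qquad|\nabla a_0|\leq{\rm const}\,\frac\nu{r^2}.
\end{equation}
In the layer $r_{\rm H}-1<r<r_{\rm H}$ we switch $a_0$ off and raise $\phi$ to $1$. This costs
${\cal O}(\nu)$. For $r>r_{\rm W}$ we take $a=0$ and $\phi=1$, so that
$T-T_0\leq\bb^2/(2g^2)=\varepsilon_+$.

In the remaining shell $r_{\rm H}<r<r_{\rm W}$, select all cubes of a grid of side
$\ell=\nu^{1/6}$ that lie inside the shell. The rest of the shell has volume ${\cal O}(\nu\ell)$, and
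there we put $a=0$, $\phi=1$. In a given cube, direct the $x_3$ axis along the radius through the
center, and let $\bb$ have its value at the center. The Dirac field differs from this constant field
by ${\cal O}(\ell/\sqrt\nu)$. In the radial gauge based at the center of the cube, $\cA_{\rm D}$
therefore differs from ${\rm diag}(\bar B,0)$ by ${\cal O}(\ell^2/\sqrt\nu)$.

Write the connection \eqref{planar} in this gauge as ${\rm diag}(\bar B,0)+a_{\rm lat}$, and set
\begin{equation}
a=\eta\,a_{\rm lat},\qquad\phi=1+\eta\,(\sqrt\rho-1).
\end{equation}
Here $\eta$ is a cutoff with bounded gradient, which vanishes near the faces of the cube and equals
$1$ at distances greater than $1$ from them. By the uniform bounds of Section~\ref{lattice}, $T$ is
bounded in the cube. Where $\eta=1$, it differs from the periodic energy density by
${\cal O}(\ell^2/\sqrt\nu)$. The cutoff layer and the incomplete lattice cells have volume
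${\cal O}(\ell^2)$, and $\bb$ varies across the cube by ${\cal O}(\ell/\sqrt\nu)$. The mean of $T-T_0$
over the cube thus exceeds that of $\varepsilon_+$ by at most
${\cal O}(1/\ell+\ell^2/\sqrt\nu)={\cal O}(\nu^{-1/6})$.

The cubes have total volume ${\cal O}(\nu^{3/2})$. Adding all the contributions, we find
\begin{equation}
E_n\leq2\pi\nu^{3/2}\int_0^\infty\frac{\varepsilon_+\,d\bb}{\bb^{5/2}}+{\cal O}(\nu^{4/3}).
\end{equation}
The substitution $\bb=m^2$ gives
\begin{equation}
\int_{\mw^2}^{\mh^2}\frac{\rho_*^2(1-\rho_*)}{\bb^{7/2}}\,d\bb
=\frac{4(\mh-\mw)(\mh+4\mw)}{15\,\mh\mw^3(\mh+\mw)^3}.
\end{equation}
With \eqref{int} and \eqref{eplus} this yields the coefficient $C_+$ in \eqref{Cpm}, and (B) is
proved.

We note that the bubble estimate of \cite{GV2}, namely the minimum over $R$ of
$\pi\beta R^3/6+2\pi\nu^2/(g^2R)$, equals $(8\pi/3)(\beta/4g^6)^{1/4}\nu^{3/2}\approx8.44\,\nu^{3/2}$.
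This is compatible with \eqref{main}. The smaller coefficient $7.4$ printed in the preprint of
\cite{GV2} has $g^2$ in place of $g^6$.

\subsection{The interior structure}

Integrating \eqref{slice} over $r>1$ and using the upper bound shows that every minimizer obeys
\begin{equation}
\int_{r>1}(\bar\rho-\rho_*)^2\,d^3x\leq\frac{8(C_+-C_-)}{\beta-g^2}\,\nu^{3/2}+{\cal O}(\nu^{4/3}).
\end{equation}
The profile $\rho_*$ vanishes for $r<r_{\rm H}$ and equals $1$ for $r>r_{\rm W}$. It is the corona
profile proposed in \cite{Mald}. Dividing by $4\pi r_{\rm W}^3/3$, we see that the root mean square of
$\bar\rho-\rho_*$ over $1<r<r_{\rm W}$ tends to zero as $\nu\to\infty$ if $\beta=1$. For the physical
couplings it is less than $0.09$ at large $\nu$.

\section{AXIAL SYMMETRY}\label{S5}

A smooth configuration is axially symmetric if the rotations about the polar axis lift to a
one-parameter group of bundle automorphisms that preserve it. This includes the ansatz of
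\cite{GV2}, but assumes no reflection symmetry or reality condition. The generator defines a smooth
Hermitian matrix field $\Psi$ \cite{FM} such that
\begin{equation}\label{Psi}
D_i\Psi=\cF_{\varphi i},\qquad D_\varphi\Phi=i\Psi\Phi .
\end{equation}
In a gauge where nothing depends on $\varphi$, one has $\Psi=-\cA_\varphi$.

Write $\Psi=\frac12(u+\tau^av^a)$, $v=(v^av^a)^{1/2}$ and $z=\cos\vartheta$. The functions $u,v$ of
$r,z$ are gauge invariant and locally Lipschitz. By \eqref{Psi},
\begin{equation}\label{uv}
\partial_zu=r^2b_r,\qquad|\partial_zv|\leq r^2|w_r|,\qquad
|\partial_ru|\leq r|b_\vartheta|,\qquad|\partial_rv|\leq r|w_\vartheta|,
\end{equation}
where the components of $\vec b,\vec w$ refer to the orthonormal frame. The eigenvalues of $\Psi$ are
$(u\pm v)/2$, and the smaller of their moduli is $\mu=\frac12\big|v-|u|\big|$. Since
$|D\Phi|^2\geq\mu^2\rho/r^2$,
\begin{equation}\label{mu}
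|D\Phi|^2+\frac\beta8(\rho-1)^2\geq\frac\beta8\qquad\text{wherever}\qquad
\mu\geq M\equiv\frac{\sqrt\beta}2\,r .
\end{equation}
The Higgs field can thus lower the energy only where an eigenvalue of $\Psi$ is small.

\subsection{Energy gap}

In this subsection only, we assume $g^2\geq1/4$, which covers the physical case. On a given sphere,
truncate both eigenvalues of $\Psi$ to the interval $[-M,M]$, let $G$ be their sum, and put
$\gamma=\partial_zG/r^2$. Since $|G|\leq2M$, we have $\av\gamma\leq\sqrt\beta/r$. According to whether
$(-M,M)$ contains no eigenvalue, one, or two, \eqref{uv} gives almost everywhere
\begin{equation}
\gamma=0,\qquad\gamma\geq\tfrac12(b_r-|w_r|),\qquad\gamma=b_r .
\end{equation}

Put $t=\min(2\bb/g^2,\sqrt\beta)$ and $\alpha=\max\{0,(1-2\bb/t)/g'^2\}$, so that
$2\bb\geq t(1-g'^2\alpha)$. Consider the expression
\begin{equation}\label{cal}
\frac{\delta b^2}{2g'^2}+\frac{|w_r|^2}{2g^2}+|D\Phi|^2+\frac\beta8(\rho-1)^2
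+t\gamma-\frac{t\alpha}2\,\delta b .
\end{equation}
We minimize over $\delta b$ and $|w_r|$, using \eqref{mu} in the first case. In the three cases,
\eqref{cal} is at least
\begin{equation}
\frac{\beta-g'^2t^2\alpha^2}8,\qquad\frac{t^2}8(1-g'^2\alpha^2),\qquad
\frac{t^2}8(4g^2-g'^2\alpha^2).
\end{equation}
The middle value, which we call $\varepsilon_{\rm ax}(\bb)$, is the smallest. Averaging \eqref{cal}
then gives $\av T-\bb^2/(2g'^2)\geq\varepsilon_{\rm ax}-\beta/r$. For $r>r_{\rm W}$ one has
$\varepsilon_{\rm ax}=\varepsilon_-$, and by \eqref{slice} the term $\beta/r$ can be omitted there.

The function $\varepsilon_{\rm ax}\leq\beta/8$ is continuously differentiable. Its second derivative is
$1/g^2$ for $2\bb<g^2\sqrt\beta$, then $-1/g'^2$ up to $2\bb=\sqrt\beta$, and zero beyond. Integrating as
in \eqref{int} and \eqref{c0}, we find for every axially symmetric configuration
\begin{equation}\label{gap}
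E\geq C_{\rm ax}\,\nu^{3/2}-\frac{4\pi\beta}{g^2}\,\nu-\sigma c_0,\qquad
C_{\rm ax}=\frac{8\pi}3\,\frac{\sqrt2\,\beta^{1/4}}{g(1+g)} .
\end{equation}
For the physical couplings $C_{\rm ax}>8.42>C_+$. Axial symmetry thus raises the energy already at
the leading order.

\subsection{Instability}

To prove (C), suppose that there is a sequence of stable axially symmetric solutions with
$n\to\infty$ and $E\leq K\nu^{3/2}$. We pass to subsequences freely. We shall find regions where the
Higgs field tends to zero but the SU(2) magnetic field does not, and show that they carry a negative
mode.

\subsubsection{Values on the axis}

The vector $\partial_\varphi$ vanishes on the axis, so $D\Psi=0$ and $\Psi\Phi=0$ there. Hence $u$ and
$v$ take constant values $u_\pm,v_\pm$ on the half-axes $z=\pm1$. Since $\Phi\neq0$ at large $r$, one
eigenvalue of $\Psi$ vanishes, and $v_\pm=|u_\pm|$. From \eqref{uv}, \eqref{flux} and \eqref{origin},
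\begin{equation}
u_+-u_-=2\nu,\qquad|v_+-v_-|\leq\liminf_{r\to0}2r^2\av{|w_r|}\leq1 .
\end{equation}
For $n\geq2$ this forces $u_-<0<u_+$ and $|u_++u_-|\leq1$. Thus $u_\pm/\nu\to\pm1$ and
$v_\pm/\nu\to1$.

\subsubsection{The large-scale limit}

Regard $U_n=u/\nu$ and $V_n=v/\nu$ as functions of $R=r/\sqrt\nu$ and $z$, with
$d^3x=2\pi\nu^{3/2}R^2\,dR\,dz$. For fixed $R_0>0$ and large $n$, the integral of
$\av T-\bb^2/(2g'^2)$ over $R>R_0$ is at most $(K+1)\nu^{3/2}$. By \eqref{uv} and the axis values,
$U_n$ and $V_n$ are bounded in $H^1$ on every rectangle $[R_0,R_1]\times[-1,1]$. They converge to
limits $U,V$, weakly in $H^1$ on these rectangles and almost everywhere, with
\begin{equation}\label{bc}
U=\pm1,\qquad V=1\qquad\text{at}\quad z=\pm1 .
\end{equation}

Let $X(R)=\int_{-1}^1[(\partial_zU-1)^2+(\partial_zV)^2]\,dz$, and let $Y(R)$ be the measure of the set
of $z$ for which $V\neq|U|$. At such points $\mu$ grows like $\nu$ and $M$ like $\sqrt\nu$, so
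\eqref{mu} applies for large $n$. Lower semicontinuity and Fatou's lemma give
\begin{equation}\label{XY}
\int_0^\infty\left(\frac X{R^2}+R^2\,Y\right)dR<\infty .
\end{equation}

We claim that \emph{$\nabla V\neq0$ on a subset of positive measure of $\{V\neq|U|\}$}. Suppose
not. Almost everywhere on $\{V=|U|\}$ one has $\nabla V=\pm\nabla U$. The Jacobian
$\partial_RV\,\partial_zU-\partial_zV\,\partial_RU$ then vanishes almost everywhere in the whole strip.
Consider
\begin{equation}
I(R)=\int_{-1}^1(V-|U|)\,\partial_zU\,dz=\int_{-1}^1V\,\partial_zU\,dz-1 .
\end{equation}
Its distributional derivative is the $z$-integral of the Jacobian. For smooth functions obeying
\eqref{bc} this is an integration by parts, and it extends to $H^1$ by density. So $I$ is constant
almost everywhere.

By \eqref{XY}, there is a sequence $R\to0$ along which $X\to0$. Then $V\to1$ uniformly in $z$, and
$I\to1$. There is also a sequence $R\to\infty$ along which $X/R^2+R^2Y\to0$, so that $Y(1+X)\to0$. The
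function $V-|U|$ vanishes at $z=\pm1$, and both it and its $z$-derivative vanish almost everywhere
outside a set of measure $Y$. Two applications of the Cauchy-Schwarz inequality give
$|I|\leq{\rm const}\;Y(1+X)\to0$. This contradiction proves the claim.

\subsubsection{The local limit}

Since $\nabla V=0$ almost everywhere on $\{V=0\}$, we may also require $V>0$ on the subset just
found. By Egorov's theorem, it contains a compact set $\Sigma$ of positive measure on which $V_n$ and
$\big|V_n-|U_n|\big|$ stay above a positive constant for large $n$. Weak convergence gives
$\liminf\int_\Sigma|\nabla V_n|>0$. As $\nabla V_n$ is bounded in $L^2$, it follows that $|\nabla V_n|$
exceeds a positive constant on a part of $\Sigma$ whose measure is bounded below.

We return to physical space and use \eqref{uv}. There are constants $c,R_0,R_1>0$, independent of
$n$, such that
\begin{equation}\label{good}
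|\vec w|\geq c,\qquad v\geq c\,\nu,\qquad\mu\geq c\,\nu
\end{equation}
on a subset of the shell $R_0\leq R\leq R_1$ of volume at least $c\,\nu^{3/2}$. The integral of $T$
over $R>R_0/2$ is ${\cal O}(\nu^{3/2})$. By the Hardy-Littlewood maximal inequality, there is a constant
$\Lambda$ such that this subset contains a point $x_n$ with
\begin{equation}\label{max}
\int_{|x-x_n|<\ell}T\,d^3x\leq\Lambda\,\ell^3\qquad\text{for all}\quad\ell<\tfrac12R_0\sqrt\nu .
\end{equation}

Translate $x_n$ to the origin. By Appendix~\ref{AA}, after gauge transformations the solutions converge
smoothly on compact sets to a solution on $\mathbb R^3$. The limit obeys \eqref{max} for all $\ell$
and has $|\vec w(0)|\geq c$.

On any fixed ball, \eqref{Psi} gives $|D\Psi|={\cal O}(\sqrt\nu)$ and $|\Psi\Phi|={\cal O}(\sqrt\nu)$.
By \eqref{good}, $v$ and $\mu$ therefore exceed $c\nu/2$ throughout the ball for large $n$. It follows
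that
\begin{equation}
|\Phi|\leq\frac{|\Psi\Phi|}\mu={\cal O}(\nu^{-1/2}),\qquad|D(v^a/v)|={\cal O}(\nu^{-1/2}).
\end{equation}
The limit thus has $\Phi=0$ and a covariantly constant unit isovector. In a suitable gauge only $W^3$
is non-zero, and by \eqref{eqs} its magnetic field is harmonic. The mean value property and
\eqref{max} show that this field is bounded. By Liouville's theorem it is constant, with magnitude
$w\geq c$.

\subsubsection{The negative mode}

A constant Yang-Mills magnetic field has the Nielsen-Olesen instability \cite{NO}. Choose axes and
gauge so that $W^3=\frac w2(x_1dx_2-x_2dx_1)$, and add to $\cA$ the off-diagonal entries $y\,d\zeta$ and
$y^*d\zeta^*$, as in \eqref{planar}. The part of the energy quadratic in $y$ is
\begin{equation}\label{NO}
\frac2{g^2}\int\left(|D_+y|^2+2|\partial_3y|^2-2w|y|^2\right)d^3x ,
\end{equation}
where $D_+$ contains $W^3$. Take $y=\eta(x/\ell)\,e^{-w|\zeta|^2/4}$, with $\eta$ smooth, compactly
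supported and equal to $1$ near the origin. The Gaussian is annihilated by $D_+$ and $\partial_3$, so
the first two terms contribute ${\cal O}(1/\ell)$. The third is negative and of order $\ell$. Fix
$\ell$ so large that \eqref{NO} is negative.

The solutions converge smoothly on the support of $y$. The same perturbation is therefore a negative
mode for all late members of the sequence, contrary to their assumed stability. This proves the first
part of (C).

\subsection{Loss of continuous symmetry}

The bundle automorphisms that cover rotations and preserve a given smooth configuration form a compact
Lie group. Indeed, they are determined by their restrictions to the frame bundle of ${\cal V}_n$ over the
unit sphere, where they form a closed group of isometries of the metric defined by the connection. If
the image of this group in SO(3) is infinite, it contains a one-parameter subgroup, which lifts. The
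configuration is then axially symmetric.

The minimizers are stable, and $E_n\leq(C_++1)\nu^{3/2}$ for large $n$. They cannot be axially
symmetric for large $n$, so their rotational symmetry group is finite. This completes the proof of (C).

The energy hypothesis in (C) agrees with the growth $11.4\,\nu^{3/2}$ observed in \cite{GV2}. It holds
rigorously for any solution that minimizes the energy within the ansatz used there. To see this, insert
into that ansatz the two radial profiles of its bubble estimate, but let the gauge profile fall linearly
from $1$ to $0$ on $\sqrt\nu<r<2\sqrt\nu$ and the Higgs profile rise linearly from $0$ to $1$ on
$2\sqrt\nu<r<3\sqrt\nu$. Their product vanishes, and all remaining terms of the reduced energy of
\cite{GV2} are ${\cal O}(\nu^{3/2})$.

\section{SUMMARY AND CONCLUDING REMARKS}\label{S6}

We have shown that the electroweak fields around a hypercharge pole have a ground state for every
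Dirac charge. For $|n|\geq2$, including all odd values, it is a stable non-Abelian monopole without line
singularities. At large charge and for the physical couplings, its regularized energy is between
$8.23\,\nu^{3/2}$ and $8.25\,\nu^{3/2}$, its averaged Higgs field is close to the corona profile, and it
has no continuous rotational symmetry. Axially symmetric solutions of comparable energy are then
saddle points.

Several questions remain open. The threshold $n_0$ comes from a compactness argument and is not
explicit. We therefore do not decide the stability of any individual solution of \cite{GV2}, such as the
one with $|n|=4$. We have not determined the finite symmetry groups of the minimizers, proved their
uniqueness, or shown that the minimizer for $|n|=2$ is the Cho-Maison monopole. For $\mh>\mz$ we confine
the limit points of $E_n/\nu^{3/2}$ to $[C_-,C_+]$ without proving convergence. Finally, our results
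concern the static classical energy in flat space. Whether a perturbed Dirac monopole relaxes to the
ground state is a separate dynamical problem, as is the extension to black holes.

\appendix

\section{REGULARITY AND FAR FIELD ZONE}\label{AA}

The arguments in this Appendix are the standard ones of Yang-Mills-Higgs theory
\cite{Uhl,Wehr,JT}, adapted to \eqref{eqs}.

\subsection{Local estimates}

Consider an $H^1$ solution with a given bound on its energy in a ball. By H\"older's inequality, the
$L^{3/2}$ norm of $\cF$ is small on all sub-balls of a sufficiently small radius, which depends only on
that bound. Uhlenbeck's theorem \cite{Uhl} then provides on each sub-ball a gauge with
$\partial_i\cA_i=0$ and $\|\cA\|_{H^1}\leq{\rm const}\,\|\cF\|_{L^2}$.

In this gauge, \eqref{eqs} expresses the Laplacian of $\Xi=(\cA,\Phi)$ as a sum of terms
$\Xi\,\partial\Xi$ and a cubic polynomial in $\Xi$. Since $H^1\subset L^6$, this source is in $L^{3/2}$.
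Hence $\Xi\in W^{2,3/2}\subset W^{1,3}$ in the interior. The source is then in $L^k$ for all $k<3$, so
$\Xi\in W^{1,k}$ for all finite $k$, and iteration gives smoothness.

Thus the energy bound controls $\cF$, $\Phi$ and all their covariant derivatives in any smaller
concentric ball. By the Arzel\`a-Ascoli theorem and patching of the local gauges \cite{Wehr}, a sequence
of solutions with energy bounded on each ball has a subsequence that converges smoothly on compact sets,
up to gauge.

\subsection{Behaviour at infinity}

If $E<\infty$, the energy in a unit ball tends to zero as its center goes to infinity. Since the
derivatives are bounded, $\cF$, $D\Phi$ and $\rho-1$ tend to zero uniformly. Commuting derivatives gives
\begin{equation}
D_jD_jD_i\Phi=D_iD_jD_j\Phi-2i\cF_{ji}D_j\Phi-i(D_j\cF_{ji})\Phi .
\end{equation}
Together with \eqref{eqs}, this implies
\begin{align}
\tfrac12\Delta|D\Phi|^2\geq\sum_i\Big[&\frac\beta2({\rm Re}\,\Phi^\dagger D_i\Phi)^2
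+\frac{g'^2}2({\rm Im}\,\Phi^\dagger D_i\Phi)^2
+\frac{g^2}2\sum_a({\rm Im}\,\Phi^\dagger\tau^aD_i\Phi)^2\Big]\nonumber\\
&-{\rm const}\,\big(|\cF|+|\rho-1|\big)\,|D\Phi|^2 .
\end{align}
The bracket is a quadratic form in $D_i\Phi$ with eigenvalues $\rho\mh^2$, $\rho\mz^2$ and $\rho\mw^2$.
Hence $\Delta|D\Phi|^2\geq\mw^2|D\Phi|^2$ for large $r$, and the maximum principle gives
$|D\Phi|^2\leq{\rm const}\,e^{-\mw r}$. By interpolation with the bounds on higher derivatives, all
derivatives of $D\Phi$ decay exponentially too. So does $\rho-1$, by the Higgs equation, and so does
$\cF_{ij}\Phi=i[D_i,D_j]\Phi$.

The field $\vec b$ is divergence-free, and by \eqref{eqs} its curl decays exponentially with all
derivatives. Its Cartesian components tend to zero and have exponentially small Laplacians, so they
admit multipole expansions. The terms of order $1/r$ and $1/r^2$ must separately have zero curl and
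divergence. The first therefore vanishes, and the second is a Coulomb field whose coefficient is fixed
by \eqref{flux}. This is \eqref{far}.

\section{MATCHING TO THE CENTRAL REGION}\label{AB}

To prove \eqref{a0}, we construct a section $\xi=(\xi_1,\xi_2)$ of $L^p\oplus L^q$ over the unit sphere
with
\begin{equation}\label{xi}
|\xi|=1,\qquad|\nabla\xi|={\cal O}(\sqrt n),\qquad|\nabla\nabla\xi|={\cal O}(n).
\end{equation}
Its two components are supported on alternate bands of latitude.

Let $N=\lceil\sqrt n\,\rceil$ and $\vartheta_j=\pi j/N$ for $j=0,\ldots,N$. Fix a smooth real function
$\eta$ supported in $[-\frac23,\frac23]$, equal to $1$ on $[-\frac13,\frac13]$, and satisfying
$\sum_{j\in\mathbb Z}\eta(x-j)^2=1$. Put $\eta_j=\eta(N\vartheta/\pi-j)$. Let $k_j=p$ for even $j$ and
$k_j=q$ for odd $j$, and let $m_j$ be an integer nearest to $\frac12k_j(1-\cos\vartheta_j)$. In the gauge
regular at the north pole, define
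\begin{equation}
\xi_1=\sum_{j\ \rm even}\eta_j\,e^{im_j\varphi},\qquad
\xi_2=\sum_{j\ \rm odd}\eta_j\,e^{im_j\varphi}.
\end{equation}
Bands of equal parity do not overlap, so $|\xi|=1$. Since $m_0=0$ and $m_N=k_N$, the section is smooth
at both poles.

On the $j$-th band, gauge away the phase $e^{im_j\varphi}$. The corresponding component becomes
$\eta_j$, whose first and second derivatives are ${\cal O}(N)$ and ${\cal O}(N^2)$. The potential becomes
\begin{equation}\label{pot}
\left[\tfrac12k_j(1-\cos\vartheta)-m_j\right]d\varphi .
\end{equation}
For $0<j<N$, the function $\sin\vartheta$ is comparable on the band to $\sin\vartheta_j\geq2/N$. The
bracket is then ${\cal O}(1+n\sin\vartheta/N)={\cal O}(N\sin\vartheta)$. Since
$|d\varphi|=1/\sin\vartheta$ and $|\nabla d\varphi|={\cal O}(1/\sin^2\vartheta)$, the form \eqref{pot} is
${\cal O}(N)$ and its derivative is ${\cal O}(N^2)$. On the two polar caps, \eqref{pot} is $k_j$ times a
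fixed smooth form that vanishes at the pole, and the same bounds hold. This proves \eqref{xi}.

The unitary matrix
\begin{equation}
{\cal U}=\begin{pmatrix}\xi_2^*&\xi_1\\-\xi_1^*&\xi_2\end{pmatrix}
\end{equation}
maps $L^n\oplus L^0$ onto $L^p\oplus L^q$, because $p+q=n$. Extend it to be independent of $r$. It pulls
$\cA_0$ back to $\cA_{\rm D}+a_0$ with $a_0=i\,{\cal U}^{-1}\nabla{\cal U}$, where each entry of
${\cal U}$ is differentiated with its own monopole connection. The bounds \eqref{xi} then give
\eqref{a0}.

\end{document}
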